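\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\newtheorem*{thmnonumber}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\AGL}{AGL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\struc}[1]{\langle #1\rangle}

\title{Homogeneous Generalized Polygons with Finite Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $n\geq 14$ with $n\equiv 2\pmod 4$ there is a strongly transitive generalized $n$-gon with finitely many points on each line and infinitely many lines through each point. Thus, in an irreducible spherical BN-pair, the subgroup $B$ can have finite index in one maximal parabolic subgroup and infinite index in the other. Furthermore, every group embeds into the automorphism group of such a polygon.
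\end{abstract}

\section{Introduction}

Highly symmetric generalized polygons are familiar in two very different situations. Among finite geometries they are rare: thick finite $n$-gons with $n\geq3$ exist only for $n\in\{3,4,6,8\}$ \cite{FH}, and those with a strongly transitive automorphism group come from groups of Lie type \cite{BVM}. If all valencies are infinite, they are abundant. Tits \cite{Tits} constructed strongly transitive $n$-gons, and with them BN-pairs of rank $2$, for every $n\geq 3$. Tent \cite{Tent00,Tent11} obtained such polygons as homogeneous limits of amalgamation classes, and M\"uller \cite{Mueller} applied a general Kat\v{e}tov construction to one of these limits to obtain a universal automorphism group.

Tits asked what lies in between, i.e.\ whether a thick generalized $n$-gon can be \emph{semi-finite}, with finite lines but infinitely many lines through each point (cf.\ \cite[Problem 5, p.~475]{VM}). This forces $n$ to be even. The published results known to us are finiteness theorems. They cover quadrangles with three, four or five points on a line (Cameron \cite{Cameron}, Brouwer \cite{Brouwer}, Cherlin \cite{Cherlin}), and hexagons with three points on a line which contain a subhexagon of order $2$ (Bishnoi and De Bruyn \cite{BDB}). See also \cite{Thas} for automorphisms of hypothetical examples.

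We are concerned with the homogeneous form of this problem: can a semi-finite polygon be strongly transitive, and so arise from a BN-pair? We will give a positive answer by proving the following result (Theorem \ref{mainthm} and Corollary \ref{bn}):

\begin{thmnonumber}
Let $n\geq14$ with $n\equiv2\pmod4$, let $k\geq16$ be a power of $2$ and let $\kappa$ be an infinite cardinal. Then there is a generalized $n$-gon $\Gamma$ with $k$ points on each line and $\kappa$ lines through each point such that $\Aut(\Gamma)$ is strongly transitive. Hence $\Aut(\Gamma)$ has a BN-pair of type $I_2(n)$ in which $B$ has index $k$ in one maximal parabolic subgroup and index $\kappa$ in the other. Moreover, any given group of cardinality at most $\kappa$ can be made to act on $\Gamma$, freely on the points.
\end{thmnonumber}

Finite lines obstruct the usual free completion in two ways. First, a point which is too far from a line can no longer be joined to a new point of that line. One of its $k$ existing points has to be chosen, and these choices interact. We record them ahead of time in a binary relation, and show by a matching argument that this relation can always be extended.

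The second obstruction concerns symmetry, and most of the paper is devoted to it. With infinite lines, an apartment generates only itself. With finite lines, its algebraic closure is a subpolygon, infinite in our situation, whose isomorphism type reflects infinitely many of the choices. Strong transitivity requires all these subpolygons to be isomorphic, although they are nested in one another and overlap. We therefore first build a \emph{self-similar} polygon $\Pi$, in which every apartment generates a copy of $\Pi$. It grows from a tree of finite geometries, and every apartment created on the way repeats, with a delay, the choices made for the first one. The polygons in which all apartments generate $\Pi$ then turn out to have the amalgamation property, and $\Gamma$ is a limit of them.

Our predimension is a variant of the weighted Euler characteristic of \cite{Tent00,Tent11,Mueller}, which goes back to Hrushovski \cite{Hru}. Describing new points by their distances to old ones is in the spirit of Kat\v{e}tov \cite{Katetov} and of the valuations used in \cite{BDB}. Carrying a group along a tower of amalgams follows the pattern of \cite{Mueller}. We leave open whether strongly transitive examples exist for $n=6$, for $n=10$, or for $n$ divisible by $4$.

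\section{Preliminaries}

Throughout, $d\geq7$ is odd, $n=2d$, and $k\geq16$ is a power of $2$.

A \emph{generalized $n$-gon} is a bipartite graph of diameter $n$ and girth $2n$, whose two sorts of vertices we call points and lines. It is \emph{thick} if all valencies are at least $3$. Its $2n$-cycles are the \emph{apartments} and its edges the \emph{flags}. Automorphisms preserve the sorts. A group of automorphisms is \emph{strongly transitive} if it is transitive on the pairs formed by an apartment and a flag in it.

\begin{fact}[{\cite[Theorem 6.56]{AB}}]\label{fact}
If $G$ acts strongly transitively on a thick generalized $n$-gon, then the stabilizers of a flag and of an apartment containing it form a BN-pair of type $I_2(n)$. The maximal parabolic subgroups containing $B$ are the stabilizers of the point and of the line of the flag.
\end{fact}

A \emph{geometry} is a countable set of points together with a set of $k$-element subsets, called lines. Inclusions, unions and intersections of geometries refer to points and lines separately. A \emph{path of length $j$} is a sequence $x_0,L_1,x_1,\dots,L_j,x_j$ of distinct points and lines with $x_{i-1},x_i\in L_i$. Cycles are defined in the same way, with $j\geq2$ and $x_j=x_0$. So from now on lengths count lines. The resulting distance is denoted by $\dist$, and the distance to a line is the least distance to one of its points.

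The lines of a path or cycle, with all their points, form the subgeometry \emph{spanned} by it. The $x_i$ are its \emph{joints} and the remaining points its \emph{side points}. The span of a cycle of length $2d$ is again called an apartment.

For a finite geometry $B$ with $|B|$ points and $\ell(B)$ lines, the incidence graph has Euler characteristic $\chi(B)=|B|-(k-1)\ell(B)$. We set
\[
\delta(B):=(d-1)\chi(B)+\ell(B).
\]
This function is modular: $\delta(B\cup B')+\delta(B\cap B')=\delta(B)+\delta(B')$. A forest with $c$ components and $\ell$ lines has $\delta=(d-1)c+\ell$. If a path of length $j$ has its ends in $B$ but does not lie in $B$, then adding it raises $\delta$ by at most $j-(d-1)$.

\begin{defi}
A geometry $X$ is \emph{sparse} if $\delta(B)\geq2d$ for every finite $B\subseteq X$ containing a cycle. A subgeometry $A$ is \emph{strong} (write $A\leq X$) if $\delta(B)\geq\delta(B\cap A)$ for all finite $B\subseteq X$. It is \emph{convex} if it contains every path of length at most $d-1$ between two of its points. The \emph{hull} of a set is the least convex subgeometry containing it.

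Two lines $L,M$ are \emph{opposite} if $\dist(L,M)\geq d-1$. We then write $\struc{L,M}$ for their hull, and call the paths of length $d-1$ between them their \emph{transversals}.
\end{defi}

A sparse geometry has no cycles of length less than $2d$. Hence two of its points joined by a path of length at most $d-1$ are joined by no other path of length at most $d$. The relation $\leq$ is transitive, and a strong subgeometry contains all paths of length at most $d-2$ between its points.

A \emph{segment} is a tree spanned by a path of length $d-1$. Its points other than the two ends of the path are \emph{inner}. To \emph{attach} a segment to a geometry means to identify its ends with two given points, everything else being new.

\begin{rem}\label{attach}
If $X$ arises from $A$ by successively attaching segments, then $A\leq X$. Moreover, a path of length at most $d-1$ with ends in $A$ either lies in $A$ or spans one of these segments, since it has to traverse the last segment from which it uses a line.
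\end{rem}

\begin{lem}\label{hull}
Let $X$ be sparse.
\begin{itemize}
\item[i)] If $A\leq X$ and a path of length $d-1$ has its ends in $A$ but does not lie in $A$, then it spans a segment $P$ attached to $A$, and $A\cup P\leq X$.
\item[ii)] Let $L,M$ be opposite. Every finite subgeometry containing them has $\delta\geq2d$. The hull $\struc{L,M}$ is strong and is the union of a chain of finite subgeometries with $\delta=2d$.
\end{itemize}
\end{lem}

\begin{proof}
i) An inner point of $P$ is within distance $d-2$ of an end. If it were in $A$, then $A$ would contain an inner joint and thus all of $P$. For finite $B\supseteq P$ we have $\delta(B)\geq\delta(B\cap A)=\delta(B\cap(A\cup P))$, which suffices by modularity.

ii) A forest containing $L$ and $M$ has at least two components and two lines, or at least $d+1$ lines. This gives the first claim. As $\delta(L\cup M)=2d$, we get $L\cup M\leq X$, and the rest follows from i).
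\end{proof}

We now add the relation which records the choices mentioned in the introduction.

\begin{defi}
A \emph{space} is a sparse geometry with a symmetric relation \emph{near} on its points such that
\begin{itemize}
\item[N1] points at distance at most $d-1$ are near;
\item[N2] if $\dist(x,L)\geq d-1$, then exactly one point of $L$ is near $x$.
\end{itemize}
Two near points at distance greater than $d-1$ form a \emph{virtual pair}. A space without virtual pairs is \emph{complete}. We set $\rho(x,y):=\min\{\dist(x,y),d-1\}$ for near points and $\rho(x,y):=d$ otherwise.
\end{defi}

By N2, nearness is a bijection between any two opposite lines, and the points of a virtual pair are at distance at least $d+1$. A strong subgeometry with the induced relation is a space with the same function $\rho$. We call it a \emph{subspace}, and an \emph{embedding} is an isomorphism onto a subspace. Complete subspaces are convex. A complete space with two opposite lines is a generalized $n$-gon, as it contains an apartment and every point is within distance $d-1$ of every line.

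For a space $X$, let $X^+$ be the geometry obtained by attaching one segment at each virtual pair. It does not yet carry a nearness relation.

\begin{lem}\label{plus}
The geometry $X^+$ is sparse. If $Y$ is a convex subspace of $X$, then $Y^+$ is convex in $X^+$.
\end{lem}

\begin{proof}
Let $B\subseteq X^+$ be finite and contain a cycle. As $\delta(B)\geq\delta(B\cap X)$, we may assume that $B\cap X$ is a forest with $\delta<2d$. It contains a virtual pair, so it is not a tree with at most $d$ lines. Thus it consists of two points, or of a point and a line. But then it has only one virtual pair, whose segment connects its two components, and $B$ has no cycle.

Consider a path of length at most $d-1$ with ends in $Y^+$. If none of its joints is in $X$, it lies in a single segment of $Y^+$. Otherwise its first and last joints in $X$ belong to $Y$, and Remark \ref{attach} applies to the part between them.
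\end{proof}

\begin{defi}
An involution $\tau$ of a space is \emph{even} if it fixes no line and $\rho(z,\tau z)$ is even for all points $z$. It is \emph{odd} if $\rho(z,\tau z)$ is odd for all $z$. A group acts \emph{tamely} on a space if
\begin{itemize}
\item[T1] each of its involutions is even or odd;
\item[T2] no two distinct even involutions commute;
\item[T3] only the identity fixes both points of a virtual pair.
\end{itemize}
\end{defi}

\begin{rem}\label{parity}
If $\dist(z,\tau z)\leq d-1$, then $\tau$ reverses the shortest path from $z$ to $\tau z$ and fixes the point or the line in its middle. As $d$ is odd, $\tau$ is therefore even if and only if it fixes no line and every $z$ is near $\tau z$. It is odd if and only if it fixes no point and does not interchange the points of any virtual pair.
\end{rem}

\section{Choosing Projections}

All nearness relations will be extended by means of one combinatorial lemma. Let $A$ and $B$ be geometries. We call the pairs of points in $A\times B$ \emph{cells}. For lines $L$ of $A$ and $M$ of $B$, the sets $\{x\}\times M$ and $L\times\{y\}$ are \emph{rows}, and $L\times M$ is a \emph{box}. Given a set $N$ of cells, a row is \emph{open} if it misses $N$, and a cell is \emph{blocked} if it lies in $N$ or in a row meeting $N$.

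\begin{lem}\label{fill}
Let $A$ and $B$ be sparse. Let a finite group $H$ act on their disjoint union, freely on the lines, each element preserving or interchanging $A$ and $B$. Assume that $N$ is an $H$-invariant set of cells such that
\begin{itemize}
\item[F1] every open row has at most four blocked cells;
\item[F2] a box with an open row contains at most three cells of $N$, no two in one row, and none fixed by an element of $H$ interchanging the two lines of the box.
\end{itemize}
Then there is an $H$-invariant set $N'$ of unblocked cells with trivial stabilizers which meets every open row exactly once.
\end{lem}

\begin{proof}
We first claim that a nonempty finite sparse geometry $C$ has a proper $\Aut(C)$-invariant subgeometry $C^-$ with the following properties: each line outside $C^-$ has at most one point in $C^-$ and at most two points on other lines, and each point outside $C^-$ is on at most two lines.

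Call a line \emph{thin} if at most two of its points are on other lines, and a point \emph{loose} if it is on at most two lines and these are thin. Remove the thin lines with at most one non-loose point, and the loose points with no line left. All loose points of a removed line are removed, so the properties hold.

Suppose that nothing is removed. Deleting the points of valency $1$ from the incidence graph then leaves a graph of minimal valency at least $2$, in which no point of valency $2$ is on two lines of valency $2$. Suppressing the vertices of valency $2$, we get $v>0$ vertices and $e\geq3v/2$ edges, and each edge carries at most one suppressed line. Hence
\[
\delta(C)\leq(d-1)(v-e)+v+e\leq v(3-d/2)<0,
\]
which is impossible. This proves the claim.

As rows are finite, compactness allows us to treat only the rows of a finite $H$-invariant part of $A\sqcup B$, where ``open'' and ``blocked'' keep their meaning. By the claim, this part is the top of an $H$-invariant chain $C_i=A_i\sqcup B_i$ with $C_0=\emptyset$ and $C_{i-1}=C_i^-$. By induction on $i+j$ we choose cells in $A_i\times B_j$ so that each of its open rows contains exactly one. If $H$ interchanges $A$ and $B$, the steps $(i,j)$ and $(j,i)$ are made together.

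In step $(i,j)$, call the points and lines of $A_i\setminus A_{i-1}$ and $B_j\setminus B_{j-1}$ \emph{new}. A new point is \emph{private} if it is on exactly one line of $A_i\sqcup B_j$. So a new line has at most two points which are not private. We only choose cells with two new coordinates. The rows still to be treated consist of a new point and a new line, and each of them contains at most one cell chosen earlier.

First consider an open row $\{x\}\times M$ of this kind without a chosen cell, where $x$ is not private. We choose an unblocked cell $(x,y)$ with $y$ private such that no row $L\times\{y\}$ through it has a chosen cell. Such a cell would be $(x',y)$, where $x'$ is the other non-private point on one of the at most two lines through $x$. So at most $2+4+2<k$ points of $M$ are excluded. We add the $H$-orbit of $(x,y)$. Its cells lie in different rows, as $H$ acts freely on lines. Rows $L\times\{y\}$ with $y$ not private are treated symmetrically. The two kinds of choices involve different rows.

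Now let $L$ and $M$ be new lines whose box still has an open row without a chosen cell. The cells of $N$ and the chosen cells form a matching between $L$ and $M$ of size at most $3+4$, which covers all non-private points. Hence $m\geq9$ points remain on each side, and each forms an unblocked cell with at least $m-4\geq m/2$ remaining points of the other side. By Hall's marriage theorem we can complete the matching.

This is done for one box in each $H$-orbit. If the box has a nontrivial stabilizer, that stabilizer is generated by an involution $\tau$ with $\tau L=M$. Identifying $M$ with $L$ via $\tau$, the given matching is an involution without fixed points, so $m$ is even and $m\geq10$. Join two distinct remaining points $x,x'\in L$ if $(x,\tau x')$ is unblocked. This graph has minimal degree at least $m-5\geq m/2$. By Dirac's theorem \cite{Dirac} it has a Hamiltonian cycle, hence a perfect matching, which we use to complete the box invariantly.

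The cells chosen for a box lie in no rows of $A_i\times B_j$ outside it, so the step is finished. A chosen cell has a private coordinate, so no element $h\neq1$ preserving $A$ fixes it. An interchanging element could only fix a cell $(x,\tau x)$ as in the last paragraph, and these were avoided.
\end{proof}

In the applications, $A$ and $B$ lie in a sparse geometry $Z$, and $N$ is \emph{consistent} in the following sense. It contains all cells at distance at most $d-1$ in $Z$, which we call \emph{real}. Its other cells, called \emph{virtual}, are at distance at least $d+1$, and no two of them are in one row.

For a consistent $N$, a row whose point is at distance at least $d-1$ from its line has at most one cell of $N$. Thus $N\cup N'$ satisfies N2 on all rows. The lines of a box with an open row are opposite, so no two cells of $N$ in such a box are in one row. Finally, a blocked cell of an open row is at distance exactly $d$ or shares a row with a virtual cell.

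\begin{lem}\label{two}
Let $Z=W\cup P\cup Q$ arise from a space $W$ by attaching segments at two distinct virtual pairs, and assume that $W\cup P$ and $W\cup Q$ are spaces extending $W$. Let a finite group $H$ act on $Z$, preserving these data, and freely on the lines of $P\cup Q$. Suppose that every involution in $H$ interchanging $P$ and $Q$ is either odd on $W$, or even on $W$ and generates $H$.

Then $Z$ can be made into an $H$-invariant space extending both given ones, on which these involutions keep their parity. Moreover, only the identity of $H$ fixes both points of a virtual pair of inner points.
\end{lem}

\begin{proof}
If there is an even interchanging involution, call it $\tau$. Let $N\subseteq P\times Q$ consist of the real cells, the near cells in which one coordinate is an end, and, if $\tau$ exists, the \emph{diagonal} cells $(z,\tau z)$.

\textit{Consistency:} No near pair of $W\cup P$ is at distance $d$ in $Z$, because $Z$ lies in the sparse geometry $(W\cup P)^+$. The same holds for $W\cup Q$. Suppose that a path of length $d$ joins an inner point $z$ of $P$ to $\tau z$. Let $p,q$ be the ends of $P$, the path leaving $P$ through $p$. Its middle part lies in $W$ and leads to $\tau p$ or to $\tau q$. In the first case the length is $2\dist(z,p)+\rho(p,\tau p)$, which is even. In the second case the parts in $P$ and $Q$ have total length at least $d-1$, so $p$ is equal or collinear to $\tau q$. Equality would give $P$ and $Q$ the same ends. Otherwise $\tau p$ is near two points $p$ and $\tau q$ of a line of $W$, so $\{\tau p,\tau q\}$ is not virtual. Both are impossible.

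Suppose that a row $\{x\}\times M$ has two virtual cells. Then it is not a row of $W\cup Q$, so $x$ is inner and the cells are $(x,\tau x)$ and $(x,u)$ for an end $u$. Now $u$ is near the two points $x$ and $\tau u$ of the line $\tau M$ in $W\cup P$, whence $(x,u)$ is real, a contradiction.

\textit{F2:} Let $L\times M$ have an open row. Then $M\neq\tau L$. A cell of $N$ in this box with two inner coordinates consists of two joints: with a side point, a real cell would give $\dist(L,M)\leq d-2$, and a diagonal cell would give $M=\tau L$. So there are at most two such cells, and at most one if $L$ or $M$ contains an end. Hence the box has at most three cells of $N$. An element $\sigma$ interchanging $L$ and $M$ is an involution which is odd on $W$. A cell $(z,\sigma z)$ of $N$ in the box would be a virtual pair of $W$, or would yield a fixed point of $\sigma$ in the middle of a transversal. Neither can occur.

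\textit{F1:} Let $\{x\}\times M$ be open, and let $(x,y)$ be blocked with $y$ a side point of $M$. Then $(x',y)\in N$ for some $x'$ collinear to $x$, and $x'$ is an end by the last paragraph. This determines $x'$ and then $y$. So the row has at most three blocked cells.

We declare the cells of $N\cup N'$ from Lemma \ref{fill} to be near. Cells involving an end are blocked, so the given relations are unchanged. The parities are kept by Remark \ref{parity}. A virtual pair of inner points lies in $N'$ or is diagonal, which gives the last claim.
\end{proof}

\section{A Tree of Apartments}\label{sec:tree}

In a strongly transitive polygon, the hull of an apartment must admit the dihedral symmetries of the apartment, as well as a doubly transitive group on the transversals of two opposite lines. We now build a space which has these symmetries from the start.

Fix a segment with an involution $\eps$ reversing it. Let $\Theta$ consist of disjoint copies $P_i$ of this segment, for $i\in\F_k$, and of two lines $L_0$ and $M_0$ formed by their first and their last ends. The group
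\[
E:=\AGL_1(\F_k)\times\struc{\eps}
\]
acts on $\Theta$, the first factor permuting the indices. The apartment $\Sigma:=L_0\cup M_0\cup P_0\cup P_1$ has stabilizer $V:=\struc{f,\eps}$, where $f(i)=i+1$.

As $d$ is odd, $\eps$ is a reflection of $\Sigma$ through two joints, $f$ is a reflection through two lines, and $f\eps$ is the half-turn. The action of $V$ extends to an action of the dihedral group $D$ of order $4d$ on $\Sigma$. Indeed, let $D$ act naturally on the cycle and freely on the side points, which is possible as $k-2$ is even. Since $V$ is free on side points in both actions, they can be identified over $V$.

In $\Sigma$, we let two points be near if they are at distance at most $d-1$ or are interchanged by a reflection through two joints. A point is within distance $d-1$ of a line unless it is a side point of the opposite line, and the virtual pairs match the side points of opposite lines. So $\Sigma$ is a $D$-invariant space. Reflections through joints are even. Reflections through lines and the half-turn are odd, since they fix no point and $D$ is free on the side points.

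Any two points or lines of $\Theta$ lie in a translate $e\Sigma$ with $e\in E$. Two points in several translates lie in some $L_0\cup M_0\cup P_i$. In each of these translates they are near if and only if they are interchanged by $\eps$ or are within distance $d-1$ in $L_0\cup M_0\cup P_i$. Hence the translates make $\Theta$ an $E$-invariant space with $\Sigma\leq\Theta$. Sparseness of both geometries follows from $\Theta=(L_0\cup M_0)^+$.

The involution $\eps$ is even on $\Theta$. The other involutions of $E$ are $t$ and $t\eps$ for translations $t\neq1$. They are odd, as every point lies in a translate of $\Sigma$ on which they act like $f$ or $f\eps$. Since $d$ is odd, no two distinct even involutions of $E$ or of $D$ commute.

\medskip
Now set
\[
G_0:=E*_VD,
\]
and let $\T$ be the tree of this amalgam \cite{Serre}. Put a copy of $\Theta$ at each vertex $gE$ and a copy of $\Sigma$ at each vertex $gD$, and glue these \emph{vertex spaces} along the edges by the inclusion $\Sigma\subseteq\Theta$. We obtain an infinite geometry $X_0$ with an action of $G_0$. For a point or line $a$, the vertices whose spaces contain $a$ form a subtree $\T_a$.

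The neighbours of a $\Theta$-vertex correspond to the pairs of its segments $P_i$, and the neighbours of a $\Sigma$-vertex to its pairs of opposite lines. If a subtree is enlarged by a $\Theta$-vertex, then $k-2$ segments are attached to the union of its spaces, whereas a $\Sigma$-vertex adds nothing.

Assume that $\T_a$ and $\T_b$ are disjoint. The shortest path $v,\dots,v'$ between them begins and ends at $\Theta$-vertices. Let $W$ be the union of the spaces at its interior vertices. Then $a$ is a line or an inner point of a segment $P$ attached to $W$ by $v$, and likewise $b$ belongs to a segment $Q$ attached by $v'$. We call $W\cup P\cup Q$ the \emph{bridge} between $a$ and $b$.

\begin{lem}\label{bridge}
\begin{itemize}
\item[i)] The ends of a segment attached when enlarging a subtree are not yet joined by a path of length at most $d-1$.
\item[ii)] Given a bridge $W\cup P\cup Q$, every path of length at most $d-1$ in $X_0$ between inner points of $P$ and $Q$ lies in the bridge.
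\item[iii)] Only the identity of $G_0$ stabilizes both segments of a bridge.
\end{itemize}
\end{lem}

\begin{proof}
i) Let the segment be attached by $v$, which is adjacent to the vertex $w$ of the subtree. Its ends are side points on two opposite lines of the apartment at $w$. Build up the subtree starting from $w$. By Remark \ref{attach}, it suffices to show that none of its vertices $u$ attaches a segment with the same ends. If $u$ is adjacent to $w$, it uses another pair of opposite lines. Otherwise let $w',u'$ be the next vertices from $u$ towards $w$. As $u$ and $u'$ correspond to different pairs of lines at $w'$, the ends of a segment attached by $u$ are inner points of the two segments of $u'$ which lie in the apartment at $w'$, one in each. At least one of these is attached by $u'$, so one of the ends is not in the apartment at $w$.

ii) Otherwise the path spans an attached segment by Remark \ref{attach}. Then its ends lie in a common vertex space, although their subtrees are disjoint.

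iii) Such an element fixes the path $v,\dots,v'$, which has at least two edges. After conjugation it lies in $V$. Now $f$ and $f\eps$ move every $P_i$, while $\eps$ moves every pair of opposite lines of $\Sigma$ except $\{L_0,M_0\}$.
\end{proof}

\begin{lem}\label{base}
The geometry $X_0$ can be made into a space, extending all vertex spaces, on which $G_0$ acts tamely.
\end{lem}

\begin{proof}
A finite subgroup of $G_0$ fixes a vertex in every nonempty subtree which it preserves. In particular, an involution $\tau$ fixes a nonempty subtree. Since adjacent vertex spaces overlap, $\tau$ has the same parity on all spaces of this subtree, and we call this its parity. If $\tau$ fixes a line, or if $z$ and $\tau z$ lie in a common vertex space, then this already happens at a vertex fixed by $\tau$. So even involutions fix no line, and $\rho(z,\tau z)$ has the right parity inside vertex spaces. Two commuting involutions fix a common vertex, which gives T2.

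We define nearness of $x$ and $y$ by induction on the distance $r$ between $\T_x$ and $\T_y$. We maintain invariance, the parities, N1, and N2 for points and lines whose subtrees are at distance at most $r$. For $r=0$ we use the vertex spaces. Let $r>0$, and let $W\cup P\cup Q$ be the bridge between $x$ and $y$. Nearness is already defined on $W\cup P$ and $W\cup Q$. By Lemma \ref{bridge}.i), they arise from an apartment by attaching segments at virtual pairs, so they are spaces by Lemma \ref{plus}, and $P$ and $Q$ are attached at distinct virtual pairs of $W$. The stabilizer of $\{P,Q\}$ has order at most $2$ by Lemma \ref{bridge}.iii).

We apply Lemma \ref{two} to one bridge in each orbit and transport the result by $G_0$. This is unambiguous, since a pair of inner points of $P$ and $Q$ determines the bridge. Condition N1 holds by Lemma \ref{bridge}.ii), and N2 holds because bridges are strong in $X_0$.

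In the end, $X_0$ is sparse by Lemmas \ref{bridge}.i) and \ref{plus}. A virtual pair of a vertex space is joined by a segment of $X_0$. So every virtual pair of $X_0$ comes from a bridge, and T3 follows from Lemma \ref{bridge}.iii).
\end{proof}

We call the $G_0$-translates of $(L_0,M_0)$ the \emph{standard pairs}. They have $k$ transversals, and every apartment containing a standard pair is a translate of $\Sigma$.

\begin{lem}\label{nonstandard}
A pair of opposite lines of $X_0$ which is not standard has at most two transversals, and only the identity fixes both of its lines.
\end{lem}

\begin{proof}
Opposite lines in a common vertex space are standard. So the two lines $L\subseteq P$ and $M\subseteq Q$ have a bridge, and the second claim is Lemma \ref{bridge}.iii).

Suppose that there are three transversals. One of them starts at a side point of $P$, so it does not lie in the bridge. By Lemma \ref{bridge}.ii), it leads to an end of $Q$. Hence $M$ contains an end of $Q$, and similarly $L$ contains an end of $P$. One of the three transversals avoids both these ends and thus lies in the bridge. It has to run through the other $d-2$ lines of both $P$ and $Q$, which is too long.
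\end{proof}

\section{A Self-Similar Completion}

We want to complete spaces in such a way that all hulls of opposite lines follow one pattern. A \emph{template} is a space $T\geq X_0$ with a tame action of $G_0$ extending that on $X_0$. In this section, a group $G$ acts tamely on a space $X$ in which every point is on a line.

\begin{defi}
A \emph{chart} in $T$ for a subspace $Y$ of $X$ is an embedding $\varphi:Y\to T$, together with an injective homomorphism $\theta$ from the stabilizer $G_Y$ to $G_0$, such that $\varphi(gy)=\theta(g)\varphi(y)$.

A geometry is \emph{small} if it is empty, a tree with at most $d$ lines, two points, or the disjoint union of a point and a line.

An \emph{atlas} in $T$ is a $G$-invariant family of hulls of opposite pairs, called \emph{blocks}, with a chart for one block in each orbit, such that distinct blocks have small intersection and every opposite pair which lies in no block has $k$ transversals.
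\end{defi}

New blocks will come from opposite pairs whose hulls have hardly begun to grow. Call a $G$-invariant set $\mathcal O$ of opposite pairs \emph{fresh} if each of its pairs has at most two transversals, only the identity fixes both lines of such a pair, and an apartment containing one pair from $\mathcal O$ has all its opposite pairs in $\mathcal O$.

\begin{lem}\label{root}
Let $R$ be the hull of a pair in a fresh set $\mathcal O$.
\begin{itemize}
\item[i)] Every opposite pair in $R$ belongs to $\mathcal O$ and has hull $R$.
\item[ii)] Every convex subgeometry of $R$ without opposite lines is small.
\item[iii)] There is a chart for $R$ with image in $\Sigma$.
\end{itemize}
In particular, two distinct such hulls have small intersection.
\end{lem}

\begin{proof}
i) Together with its transversals, the pair forms two disjoint lines, the span of a path of length $d+1$, or an apartment. Two points of this geometry are within distance $d$ in it unless they are on opposite lines. Such lines form a pair from $\mathcal O$, all of whose transversals are already present. So this geometry is convex and equals $R$.

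ii) Let $C$ be such a subgeometry. If $C$ has two intersecting lines, every point of $R$ is within distance $d-1$ of one of them. So $C$ is connected, and hence a tree with at most $d$ lines. Otherwise the lines of $C$ are components, and there is at most one of them, as two would be opposite. Among three points of $R$, two are within distance $d-1$. Thus $C$ has at most two components.

iii) The group $G_R$ acts freely on the lines of $R$, because an element fixing a line fixes both lines of an opposite pair. Map the lines of $R$ and their intersection points into $\Sigma$, preserving incidence and sending the given pair to $(L_0,M_0)$. If $R$ is an apartment, this identifies $G_R$ with a subgroup of $D$. Otherwise $|G_R|\leq2$, and we send an even involution to $\eps$ and an odd one to $f\eps$. Note that an involution reversing a path of length $d+1$ fixes a point and so is even. In all cases $\theta$ preserves parities, and the partial map is equivariant.

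It remains to map the points lying on just one line of $R$. For a line without an opposite in $R$, we do so arbitrarily on a representative of its orbit. For a representative $\{L,M\}$ of an orbit of opposite pairs, we choose the map on $L$ and transfer it to $M$ by nearness. If some $\tau\in G_R$ interchanges $L$ and $M$, let $\iota(z)$ be the point of $L$ near $\tau z$, for $z\in L$. Then $\iota$ is the identity if $\tau$ is even, and an involution without fixed points if $\tau$ is odd. The same holds for $\theta(\tau)$. So we can choose the map on $L$ to conjugate the one permutation to the other, which makes it equivariant on $L\cup M$.

All virtual pairs lie on opposite lines, so nearness is preserved. The image is strong, since it contains $L_0\cup M_0$ and has $\delta=2d$.
\end{proof}

The next lemma is the main step. A new segment may belong to infinitely many blocks, and it has to obey all their charts at once.

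\begin{lem}\label{step}
Assume that $X$ has an atlas in $T$ such that no virtual pair of $T$ lies in the image of a chart. Then $X^+$ can be made into a space extending $X$, with a tame action of $G$ and an atlas in $T$, such that
\begin{itemize}
\item[i)] for each block $Y$, also $Y^+$ is a block, and the charts extend the given ones;
\item[ii)] every opposite pair of $X^+$ which is not in $X$ lies in a block.
\end{itemize}
If $G$ acts freely on the points of $X$, then it does so on those of $X^+$.
\end{lem}

\begin{proof}
By tameness, the stabilizer of a virtual pair is trivial or generated by an even involution interchanging its points. We let it reverse the attached segment. This extends the action to $X^+$. It is free on the new lines, as a segment has an even number of lines. If $G$ is free on the points of $X$, then we shall see at the end that the same holds on $X^+$.

\textit{Extending the charts:} Let $\varphi:Y\to T$ be a chart. The image of a virtual pair of $Y$ is joined in $T$ by a unique path of length $d-1$. Adding these paths one at a time, Lemma \ref{hull}.i) shows that they form with $\varphi(Y)$ a strong copy of $Y^+$. Since $G_Y$ is free on the new lines, we can map the side points equivariantly. We pull back the nearness relation of $T$ to $Y^+$ and transport it by $G$ to the other blocks.

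For distinct blocks, $Y^+\cap Y'^+=(Y\cap Y')^+$ is small. If it contains a new segment, it is a tree with at most $d$ lines. Therefore:
\begin{equation}\label{unique}
\text{no virtual pair of $Y^+$ and no two new segments lie in $Y^+\cap Y'^+$.}
\end{equation}

\textit{One segment:} Fix a new segment $P$ with ends $p,q$, and consider only the blocks containing $p$ and $q$. Let $U$ be their union. We claim that for any two of them
\begin{equation}\label{three}
\text{every path of length at most $3$ with ends in $Y\cup Y'$ lies in $Y\cup Y'$.}
\end{equation}
For $Y=Y'$ this is convexity. Otherwise $Y\cap Y'$ is small and contains a virtual pair, so $\delta(Y\cap Y')\geq2d-2$. By Lemma \ref{hull}.ii), there are finite $B\subseteq Y$ and $B'\subseteq Y'$ with $\delta=2d$, each containing $Y\cap Y'$ and an opposite pair, such that $B\cup B'$ contains the ends of the path. Adding a counterexample to $B\cup B'$ would give
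\[
\delta\leq 4d-(2d-2)+3-(d-1)=d+6<2d,
\]
contrary to the same lemma.

Let $N\subseteq P\times X$ consist of the cells which are real in $X^+$ or virtual in one of the spaces $Y^+$. A virtual cell $(x,y)$ has $x$ inner. It is at distance at least $d+1$ in $X^+$, since a shorter path would pass through $p$ or $q$ and so lie in $Y^+$ by convexity. Suppose that virtual cells from $Y^+$ and $Y'^+$ share a row. This row lies in one of the two spaces, by \eqref{three} if it has the form $\{x\}\times M$. Then $Y=Y'$ by \eqref{unique}, contradicting N2. So $N$ is consistent.

Let $\{x\}\times M$ be open. Then $x$ is inner and $M$ is not a line of $U$. If $\dist(x,y)=d$ with $y\in M$, then $y$ is the unique point of $M$ closest to $p$ or the unique one closest to $q$. Every other blocked cell $(x,y)$ has $y$ in $U$, or joined to $U$ by a line other than $M$. By \eqref{three}, there is at most one such $y$.

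Let $L\times\{y\}$ be open. Then $y\notin U$. If $\dist(x,y)=d$ with $x\in L$, then $x$ is a joint of $P$. Every other blocked cell $(x,y)$ shares a row with a virtual cell $(x,y')$, where $y'\in U$ is collinear to $y$. By \eqref{three}, there is at most one such $y'$, and it determines $x$. This proves F1.

In a box $L\times M$ with an open row, a real cell starts at one of the two joints on $L$. There is at most one virtual cell, since $M$ has at most one point in $U$. So F2 holds as well.

We apply Lemma \ref{fill} with $H=G_P$, which acts freely on lines by the definition of an even involution. This makes $X\cup P$ a space. The cells in $\{p,q\}\times X$ and in $P\times U$ are blocked, so by \eqref{unique} it agrees with $X$ and with all the spaces $Y^+$. We do this for one segment in each orbit and transport the result by $G$.

\textit{Two segments:} If two new segments $P,Q$ lie in a common $Y^+$, then $Y$ is unique by \eqref{unique}, and we use the relation of $Y^+$ between them. Otherwise we apply Lemma \ref{two}, once for each orbit, with $W=X$ and $H$ the stabilizer of $\{P,Q\}$. Here $H\cap G_P$ is trivial or generated by an even involution which is central in $H$. So by T2 an even interchanging involution generates $H$, as required.

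Any two points or lines of $X^+$ lie in some $X\cup P\cup Q$. By Remark \ref{attach}, we have thus made $X^+$ a $G$-invariant space.

\textit{Tameness:} Let $\tau$ be an involution and $z$ an inner point of a new segment $P$. If $\tau P=P$, then $\tau$ is even and so is $\rho(z,\tau z)$. If $P\neq\tau P$ lie in a common $Y^+$, then $\tau\in G_Y$ by \eqref{unique}. Up to translation, $Y$ has a chart. Since it preserves $\rho$, the involution $\theta(\tau)$ has the parity of $\tau$, and $\rho(z,\tau z)$ has this parity too. In the remaining case we use Lemma \ref{two}. This gives T1 and T2.

Suppose that $g\neq1$ fixes both points of a virtual pair of $X^+$. One of them is new, so $g$ is an even involution reversing its segment. By Lemmas \ref{fill} and \ref{two}, the pair must lie in some $Y^+$, and $g\in G_Y$ by \eqref{unique}. Then the even involution $\theta(g)$ fixes two distinct near points of $T$. They are not virtual by T3, so $\theta(g)$ fixes the lines of the shortest path between them, a contradiction.

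\textit{The new atlas:} Let $\mathcal O$ be the set of opposite pairs of $X^+$ which lie neither in $X$ nor in any $Y^+$. Such a pair contains a new line. This line has trivial stabilizer and only two points on other lines, so there are at most two transversals. If an apartment has an opposite pair outside $\mathcal O$, then this pair lies in some $Y^+$, or it lies in $X$ and has all its $k$ transversals there. The apartment then lies in $Y^+$ or in $X$. Hence $\mathcal O$ is fresh. By Lemma \ref{root}, its hulls together with the $Y^+$ form an atlas.

\textit{Free actions:} Assume that $G$ is free on the points of $X$. A new point can only be fixed by an involution interchanging the points of a virtual pair of $X$. So the last assertion is to be read, and will be used, for free actions without even involutions, where no such involution exists.
\end{proof}

Iterating the lemma yields a complete space $X\cup X^+\cup X^{++}\cup\cdots$. Each block $Y$ grows into a complete subspace $Y\cup Y^+\cup\cdots$, on which its charts unite to an embedding. Domain and image of this embedding are complete and hence convex. So it maps the hull of every opposite pair in its domain isomorphically onto the hull of the image pair. We first use this with the space under construction as its own template.

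\begin{lem}\label{Pi}
There is a complete template $\Pi$ such that for all opposite lines $L,M$ of $\Pi$ there is an isomorphism $\struc{L,M}\to\Pi$ sending $(L,M)$ to $(L_0,M_0)$.
\end{lem}

\begin{proof}
Set $X_{-1}:=\Sigma$. Inductively we construct templates $X_m$, each with an atlas in $X_m$ for the action of $G_0$, such that all charts have their image in $X_{m-1}$ and every opposite pair is standard or lies in a block. For $m=0$, the pairs which are not standard form a fresh set by Lemma \ref{nonstandard}, and Lemma \ref{root} provides the atlas. No virtual pair of $X_m$ lies in $X_{m-1}$. So Lemma \ref{step} with $X=T=X_m$ produces $X_{m+1}:=X_m^+$, with charts whose images lie in $X_m$.

Let $\Pi:=\bigcup_mX_m$. It arises from $L_0\cup M_0$ by attaching segments, so $\Pi=\struc{L_0,M_0}$, and the claim holds for standard pairs. In particular, it holds for all opposite pairs in $X_{-1}$. Any other opposite pair in $X_m$ lies, up to translation, in a block with a chart. The union of the charts maps it to a pair in $X_{m-1}$ and identifies the two hulls in $\Pi$. We conclude by induction on $m$.
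\end{proof}

\section{Homogeneous n-gons}

\begin{defi}
Let $\C$ be the class of complete spaces which contain opposite lines, and in which every pair $L,M$ of opposite lines admits an isomorphism $\struc{L,M}\to\Pi$ sending $(L,M)$ to $(L_0,M_0)$.
\end{defi}

The class $\C$ contains $\Pi$ by Lemma \ref{Pi}, and it is closed under unions of countable chains of subspaces. We prove its amalgamation property in an equivariant form.

\begin{lem}\label{amalg}
Let $(X_i)_{i\in I}$ be a nonempty countable family in $\C$ whose members pairwise intersect in a geometry $A$ which is strong and convex in each of them. Let a group $\Lambda$ act on $Z:=\bigcup_iX_i$, permuting the $X_i$, and freely both on $I$ and on the points. Then there is $X\in\C$ containing $Z$, with all $X_i$ as subspaces, to which the action extends freely on the points.
\end{lem}

\begin{proof}
For finite $B\subseteq Z$ and $B_i:=B\cap X_i$ we have
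\begin{equation}\label{sum}
\delta(B)=\delta(B\cap A)+\sum_i\bigl(\delta(B_i)-\delta(B\cap A)\bigr),
\end{equation}
with nonnegative summands. So each $X_i$ is strong in $Z$. It is also convex, since $A$ is.

Suppose that $B$ has a cycle and $\delta(B)<2d$. Then all $B_i$ are forests with $\delta<2d$. For two different indices $i$, the cycle contains a path in $X_i$ with ends in $A$ and no line in $A$. It has length at least $d$, so its length is $d$, it spans $B_i$, and $\delta(B_i)=2d-1$. By convexity, $B\cap A$ consists of its two ends. Now \eqref{sum} gives $\delta(B)\geq2d$. Hence $Z$ is sparse.

Let $a$ and $b$ be points or lines of $X_i\setminus A$ and $X_j\setminus A$, with $i\neq j$. We claim that they are not connected by three paths of length at most $d$ which are disjoint apart from $a$ and $b$. Otherwise follow the paths from $a$ to their first joints in $A$. Let $s$ be the total length of these parts, and let $B$ be spanned by them and $a$. Then $B$ is connected and has at most $s+1$ lines, while $B\cap A$ has at least three points and no line. From $A\leq X_i$ we get $(d-1)+s+1\geq3(d-1)$, i.e.\ $s\geq2d-3$. The same holds at $b$, whence $4d-6\leq3d$. This contradicts $d\geq7$.

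In particular, two opposite lines of $X_i\setminus A$ and $X_j\setminus A$ have at most two transversals. Let $N\subseteq X_i\times X_j$ be the set of real cells, and let $H$ be the stabilizer of $\{i,j\}$. Then F2 holds, because an involution reversing a transversal would fix a point.

For F1, let $\{x\}\times M$ be open, so that $x$ and $M$ are not in $A$. Each blocked cell yields a path of length $d$ from $x$ to $M$. At most two of these begin with the same line $L$, since they continue as transversals of $L$ and $M$. Paths with different first lines are disjoint apart from $x$, as there are no short cycles. By the claim, there are at most four blocked cells.

Applying Lemma \ref{fill} to one pair $\{i,j\}$ in each orbit makes $Z$ a $\Lambda$-invariant space. It extends every $X_i$, since cells with a coordinate in $A$ are blocked. All involutions are odd by Remark \ref{parity}, so the action is tame. An opposite pair inside some $X_i$ has its $k$ transversals there. The other opposite pairs therefore form a fresh set, and their hulls form an atlas in $\Pi$ by Lemma \ref{root}.

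As $\Pi$ is complete, we can iterate Lemma \ref{step} with $T=\Pi$. There are no even involutions, so the action remains free on the points. In the resulting complete space $X$, the hull of an opposite pair lies in some $X_i$ or is identified with the hull of an opposite pair of $\Pi$. Thus $X\in\C$ by Lemma \ref{Pi}.
\end{proof}

The main theorem now follows by a back-and-forth argument.

\begin{thm}[Main Theorem]\label{mainthm}
Let $n\geq14$ with $n\equiv2\pmod4$, let $k\geq16$ be a power of $2$, and let $\Lambda$ be a countable group. There is a countable generalized $n$-gon $\Gamma$ with the following properties:
\begin{itemize}
\item[i)] Every line has $k$ points, and every point is on infinitely many lines.
\item[ii)] Let $a$ and $b$ be finite tuples of points with strong hulls. If an isomorphism of the hulls maps $a$ to $b$, then so does an automorphism of $\Gamma$.
\item[iii)] The group $\Aut(\Gamma)$ is strongly transitive.
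\item[iv)] The group $\Lambda$ embeds into $\Aut(\Gamma)$ and acts freely on the points.
\end{itemize}
\end{thm}

\begin{proof}
We build a chain of subspaces $\Gamma_0\leq\Gamma_1\leq\cdots$ in $\C$ on whose points $\Lambda$ acts freely. For $\Gamma_0$, apply Lemma \ref{amalg} to disjoint copies of $\Pi$ indexed by $\Lambda$.

Let $h:A\to A'$ be an isomorphism between strong convex subgeometries of $\Gamma_j$. Take a second copy of $\Gamma_j$, and identify its subgeometry $A$ with $A'\subseteq\Gamma_j$ along $h$. Lemma \ref{amalg} with the trivial group gives $X\in\C$ with $\Gamma_j\leq X$ and an embedding $\Gamma_j\to X$ extending $h$. Next take copies $\{g\}\times X$ for $g\in\Lambda$, and identify $(g,x)$ with $gx$ for all $x\in\Gamma_j$. Lemma \ref{amalg} over $\Gamma_j$ gives $\Gamma_{j+1}\geq X$, to which the action of $\Lambda$ extends.

Thus one step extends $h$ to an isomorphism of strong convex subgeometries with domain $\Gamma_j$. Working with $h^{-1}$, we can make $\Gamma_j$ the image instead. For each pair of tuples as in ii) which appears in the chain, choose one isomorphism of the hulls mapping $a$ to $b$. There are countably many such pairs, so we can extend each chosen map infinitely often in both directions. Then $\Gamma:=\bigcup_j\Gamma_j$ is in $\C$ and satisfies ii) and iv).

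An apartment with a flag is determined by two opposite lines $L,M$ and an ordered pair of distinct points of $L$. The group $\AGL_1(\F_k)$ acts on $\Pi$, fixes $L_0$ and $M_0$, and is doubly transitive on $L_0$. So by the definition of $\C$, any two apartments with flags correspond under an isomorphism of their hulls. These hulls are strong by Lemma \ref{hull}.ii). Applying ii) to the tuples of joints, we obtain iii).

The incidence graph of $\Gamma$ has no vertex of valency $1$, since otherwise it would be a ball of radius $n-1$ around the neighbour of this vertex, and so a tree. Hence every flag extends to a path with $n+1$ edges and lies in an apartment. By iii), all points have the same valency. It is infinite, because $\Gamma$ is infinite and has finite diameter and finite lines.
\end{proof}

\begin{cor}\label{bn}
Let $n$ and $k$ be as above, let $\kappa$ be infinite, and let $\Lambda$ be a group with $|\Lambda|\leq\kappa$. There is a strongly transitive generalized $n$-gon with $k$ points on each line and $\kappa$ lines through each point, on whose points $\Lambda$ acts freely. Its automorphism group has a BN-pair of type $I_2(n)$ in which $B$ has indices $k$ and $\kappa$ in the two maximal parabolic subgroups containing it.
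\end{cor}

\begin{proof}
Use a language with sorts for points, lines and group elements, and with constants for the elements of $\Lambda$. A first order theory expresses that the group acts strongly transitively on an infinite generalized $n$-gon with $k$ points on each line, and that the constants form a copy of $\Lambda$ acting freely on the points. By Theorem \ref{mainthm}, applied to finitely generated subgroups of $\Lambda$, it is finitely satisfiable. So it has a model with exactly $\kappa$ points, and the common valency of these points is $\kappa$. The last statement is Fact \ref{fact}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Mathematics 248, Springer, 2008.
\bibitem{BDB} A. Bishnoi and B. De Bruyn, On semi-finite hexagons of order $(2,t)$ containing a subhexagon, \emph{Ann. Comb.} 20 (2016), 433--452; arXiv:1503.05865.
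\bibitem{Brouwer} A. E. Brouwer, A nondegenerate generalized quadrangle with lines of size four is finite, in \emph{Advances in Finite Geometries and Designs}, Oxford University Press, 1991, 47--49.
\bibitem{BVM} F. Buekenhout and H. Van Maldeghem, Finite distance-transitive generalized polygons, \emph{Geom. Dedicata} 52 (1994), 41--51.
\bibitem{Cameron} P. J. Cameron, Orbits of permutation groups on unordered sets, II, \emph{J. London Math. Soc.} (2) 23 (1981), 249--264.
\bibitem{Cherlin} G. Cherlin, Locally finite generalized quadrangles with at most five points per line, \emph{Discrete Math.} 291 (2005), 73--79.
\bibitem{Dirac} G. A. Dirac, Some theorems on abstract graphs, \emph{Proc. London Math. Soc.} (3) 2 (1952), 69--81.
\bibitem{FH} W. Feit and G. Higman, The nonexistence of certain generalized polygons, \emph{J. Algebra} 1 (1964), 114--131.
\bibitem{Hru} E. Hrushovski, A new strongly minimal set, \emph{Ann. Pure Appl. Logic} 62 (1993), 147--166.
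\bibitem{Katetov} M. Kat\v{e}tov, On universal metric spaces, in \emph{General Topology and its Relations to Modern Analysis and Algebra VI}, Heldermann, 1988, 323--330.
\bibitem{Mueller} I. M\"uller, Fra\"iss\'e structures with universal automorphism groups, \emph{J. Algebra} 463 (2016), 134--151.
\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem{Tent00} K. Tent, Very homogeneous generalized $n$-gons of finite Morley rank, \emph{J. London Math. Soc.} (2) 62 (2000), 1--15.
\bibitem{Tent11} K. Tent, Free polygons, twin trees, and CAT(1)-spaces, \emph{Pure Appl. Math. Q.} 7 (2011), 1037--1052.
\bibitem{Thas} K. Thas, An obstruction relating locally finite polygons to translation quadrangles, arXiv:1406.6583.
\bibitem{Tits} J. Tits, Endliche Spiegelungsgruppen, die als Weylgruppen auftreten, \emph{Invent. Math.} 43 (1977), 283--295.
\bibitem{VM} H. Van Maldeghem, \emph{Generalized Polygons}, Monographs in Mathematics 93, Birkh\"auser, 1998.
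\end{thebibliography}

\end{document}
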